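\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\ffi}{\varphi}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\hh}{\mathrm{H}^s}
\newcommand{\D}{\mathrm{D}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Per}{\mathcal{P}^s}
\newcommand{\dist}{\operatorname{dist}}

\title[Regularity of mean convex fractional curvature flows]{Regularity of the arrival time and curvature estimates for mean convex fractional curvature flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

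\begin{document}

\begin{abstract}
We consider the level set solution of the $s$-fractional mean curvature flow starting from a bounded set with positive fractional curvature, in any dimension and for any $s\in(0,1)$. We prove that the arrival time is of class $C^{1,\alpha}$, and that its critical points are exactly the singular points of the flow. At all other points, both before and after singularities occur, the evolving set has interior and exterior tangent balls with radius bounded from below by a negative power of the fractional curvature. In particular, the flow cannot become singular as long as the fractional curvature stays bounded. The proof requires neither a monotonicity formula nor a classification of minimal cones.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The fractional mean curvature flow moves the boundary of a set in $\R^d$ with inner normal velocity equal to its $s$-fractional curvature $\hh$, the first variation of the fractional perimeter of \cite{crs}. Smooth solutions exist for a short time \cite{jl1}, and may develop singularities before extinction, even in the plane \cite{csv1}. The level set method continues the evolution for all times \cite{i,cmp}, and the resulting solutions are stable under perturbations of the curvature, including the limits $s\to0$ and $s\to1$ \cite{cdnp}. These results are based on the comparison principle, and do not say where the weak solution is a smooth one, nor what happens where it is not.

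For the classical flow, such questions were first answered for \emph{mean convex} sets. These move monotonically, so that the whole evolution is described by the \emph{arrival time} $u(x)$, the time at which the boundary passes through $x$ \cite{es}. The central fact of the theory is that the speed controls the geometry: the second fundamental form, and indeed the inverse radii of the largest interior and exterior tangent balls, are bounded by a multiple of the mean curvature \cite{w1,w2,hs,sw,a,hk}. As a consequence, $u$ is of class $C^{1,1}$ and the flow is smooth outside the critical set of $u$ (see \cite{cm}).

Much less is available in the fractional case. Positivity of $\hh$ is preserved by smooth solutions \cite{sv}, and mean convexity and outward minimality are studied for level set solutions in \cite{cn2}. The implication from bounded fractional curvature to smoothness entered as a hypothesis in \cite{csv2}, and was proved for \emph{convex} sets in \cite{jl2}. To our knowledge, it was not known for mean convex sets, even up to the first singular time. The classical arguments do not carry over. No analogue of Huisken's monotonicity formula is known \cite{cn1}, and there are convex shrinkers other than balls and cylinders \cite{cn3}. The fractional curvature and the principal curvatures have different homogeneity. Finally, one has to reckon with singular stationary cones, which exist in dimension $8$ for every $s$ \cite{dpw} and in dimension $7$ for small $s$ \cite{p}.

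In this paper we prove that the speed controls the geometry of mean convex fractional flows, for all $d\ge2$ and $s\in(0,1)$, and through all singularities. Our main result, Theorem \ref{main}, provides $\alpha=\alpha(d,s)>0$ such that, if the initial set has $C^2$ boundary and positive fractional curvature, then the arrival time is locally of class $C^{1,\alpha}$, and the flow is a classical solution near a point $x$ if and only if $\D u(x)\ne0$. Moreover, at such a point the evolving set has interior and exterior tangent balls of radius
\begin{equation}\label{intro1}
c\,(\hh)^{-1/\alpha},
\end{equation}
where $c>0$ is uniform for times bounded away from zero. It follows that the singular set has dimension at most $d-\alpha$, and that $\hh$ blows up, at least at a power rate, whenever a singular time is approached (Corollary \ref{blowup}).

The idea of the proof comes from the equation satisfied by the speed along a smooth flow \cite{sv},
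\begin{equation}\label{jacobi}
\partial_t\hh(x)=2\int_{\partial E_t}\frac{\hh(y)-\hh(x)}{|x-y|^{d+s}}\ud\mathcal H^{d-1}(y)+\hh(x)\int_{\partial E_t}\frac{|\nu(x)-\nu(y)|^2}{|x-y|^{d+s}}\ud\mathcal H^{d-1}(y).
\end{equation}
Unlike the squared second fundamental form, the last integral has a \emph{pointwise} lower bound of order $\rho^{-1-s}$ as soon as $E_t$ is far from a half-space in a ball of radius $\rho$ containing $x$. Hence, near a point where the flow is not flat at any scale, a small negative power of the parabolic distance should be a subsolution of \eqref{jacobi}, and should force the speed to blow up. The difficulty is that the surface carrying \eqref{jacobi} has no regularity at all.

In Section \ref{secspeed} we carry out this argument without ever using \eqref{jacobi}. We compare two time slices of the flow by means of a map which displaces each point by a prescribed distance and is conformal at the contact point. The error due to this map does not depend on the geometry of the sets, while the freedom in the direction of the displacement produces the gain corresponding to the last term in \eqref{jacobi}. The complementary statement, that a flow which is close in measure to a half-space is classical shortly afterwards, is proved in Section \ref{secflat}, using the density and energy estimates of Section \ref{seclevel}. The two results are combined in Section \ref{secmain}.

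Several ingredients have a history. Displacements by a variable distance go back to Caffarelli's work on free boundaries \cite{caf}, and the doubling of variables in Section \ref{secspeed} is a form of the weak Bernstein method \cite{ba}. The behaviour of positive Jacobi fields near singular points is a classical tool for minimal surfaces \cite{si}; for related uses of the nonlocal Jacobi operator in the stationary case see \cite{cc,dfv}. The improvement of flatness follows the scheme of \cite{crs}, and the energy estimate is a calibration argument in the spirit of \cite{cab}.

We point out what is not proved here. Our exponent $\alpha$ is not explicit. The shrinking ball shows that $\alpha\le s$, and $\alpha=s$ in \eqref{intro1} would be the scale invariant analogue of the estimate in \cite{a}. It would be interesting to reach this value; we expect it to be tied to the decay rate of positive Jacobi fields on stationary cones. We also leave open whether blow-up limits are convex.

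\section{Level set formulation and arrival time}\label{seclevel}

Throughout the paper $d\ge2$ and $s\in(0,1)$ are fixed, and constants depending only on $d$ and $s$ are called \emph{universal}. We set
$$
K(z):=|z|^{-d-s},\qquad \I(A,B):=\int_A\int_BK(x-y)\ud y\ud x,\qquad \Per(A):=\I(A,A^c).
$$

\subsection{The viscosity inequalities}
The fractional curvature of a set $A$ at a point $x$ is
\begin{equation}\label{defH}
\hh(x,A):=\lim_{r\to0^+}\int_{\R^d\setminus B_r(x)}\big(\chi_{A^c}(y)-\chi_A(y)\big)K(y-x)\ud y .
\end{equation}
If $A\subseteq A'$ and $\hh(x,A')$ is finite, then
\begin{equation}\label{incl}
\hh(x,A)=\hh(x,A')+2\int_{A'\setminus A}K(y-x)\ud y .
\end{equation}
Assume that $A^c$ contains a ball of radius $R$ with $x$ on its boundary. Then the limit \eqref{defH} exists in $(-\infty,+\infty]$, and for $0\le a<b\le+\infty$
\begin{equation}\label{extball}
\int_{\{a<|y-x|<b\}}(\chi_{A^c}-\chi_A)(y)K(y-x)\ud y\ge-C\,\frac{\min\{b,R\}^{1-s}}{R}.
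\end{equation}

Let $\Omega$ be a bounded open set with $C^2$ boundary and let $E_0:=\overline\Omega$. We always assume that $E_0$ is \emph{strictly mean convex}, namely
\begin{equation}\label{meanconvex}
h_0:=\frac12\min_{x\in\partial E_0}\hh(x,E_0)>0 .
\end{equation}
Let $v$ be the viscosity solution to
$$
\partial_tv+|\D v|\,\hh\big(x,\{v(\cdot,t)\ge v(x,t)\}\big)=0
$$
whose initial datum is the truncated signed distance from $\partial\Omega$, positive in $\Omega$. For existence and for the comparison principle between semicontinuous sub and supersolutions we refer to \cite{i,cmp} and \cite[Section 2.3]{cdnp}. We set
$$
E_t:=\{v(\cdot,t)\ge0\},\qquad D_t:=\{v(\cdot,t)\le0\}.
$$
Both families are closed in space-time, and their characteristic functions are subsolutions. In the formulation of \cite{i} (see also \cite[Section 2.2]{cnr}), the test function replaces the solution only in an arbitrarily small ball. Letting the radius of this ball go to zero, one gets the following property, where $A_t$ stands for either $E_t$ or $D_t$.
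\begin{itemize}
\item[(V)] Let $\bar t>0$, $\bar x\in A_{\bar t}$, and let $\xi$ be of class $C^2$ near $(\bar x,\bar t)$, with $\D\xi(\bar x,\bar t)\neq0$. If $\xi(x,t)\le\xi(\bar x,\bar t)$ for all $(x,t)$ near $(\bar x,\bar t)$ such that $x\in A_t$ and $t\le\bar t$, then
$$
|\D\xi(\bar x,\bar t)|\,\hh(\bar x,A_{\bar t})\le\partial_t\xi(\bar x,\bar t).
$$
\end{itemize}
As usual for parabolic equations, only past times are needed here. In the situation of (V) the set $A_{\bar t}$ has an exterior ball at $\bar x$, so that $\hh(\bar x,A_{\bar t})$ is finite. Property (V) is invariant under rigid motions, time translations and the scaling $(x,t)\mapsto(\rho x,\rho^{1+s}t)$.

Applying (V) and \eqref{extball} at the first time when a shrinking ball touches $A_t$, we find a universal $C_0$ such that
\begin{equation}\label{balls}
A_t\cap B_R(y)=\emptyset\quad\Longrightarrow\quad A_{t+\tau}\cap B_{R-C_0\tau R^{-s}}(y)=\emptyset\qquad\text{for }0\le 2C_0\tau\le R^{1+s}.
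\end{equation}

The next statement is essentially known (compare \cite{es,cn2}).

\begin{proposition}\label{arrival}
There exists a function $u:\R^d\to[0,+\infty)$, with Lipschitz constant at most $1/h_0$, such that $\{u>0\}=\Omega$ and $E_t=\{u\ge t\}$, $D_t=\{u\le t\}$ for all $t>0$.
\end{proposition}

\begin{proof}
The parallel sets close to $E_0$ have curvature larger than $h_0$. By (V), we deduce that $\dist(\cdot,\Omega^c)\ge h_0\tau$ on $E_\tau$ for small $\tau>0$. Hence $E_\tau+y$ does not meet $D_0$ if $|y|<h_0\tau$, and by comparison
$$
(E_{t+\tau}+y)\cap D_t=\emptyset\qquad\text{for all }t\ge0,\ |y|<h_0\tau .
$$
In particular $E_{t+\tau}\subseteq D_t^c\subseteq E_t$. Set $u(x):=\sup\{t:x\in E_t\}$ in $\Omega$, and $u:=0$ elsewhere. This is finite by comparison with a large ball, and positive in $\Omega$ by \eqref{balls}. The remaining claims follow from the displayed property and from the closedness of the two families.
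\end{proof}

The function $u$ is the \emph{arrival time} of the flow.

\subsection{Density and energy estimates}

\begin{lemma}\label{density}
There exists a universal $\delta_0>0$ such that, for all $t>0$, $\rho>0$ and $x\in\R^d$:
\begin{itemize}
\item[(i)] if $|D_t\cap B_\rho(x)|\le\delta_0\rho^d$, then $D_t\cap B_{\rho/2}(x)=\emptyset$;
\item[(ii)] if $|E_t\cap B_\rho(x)|\le\delta_0\rho^d$, then $E_{t+\rho^{1+s}}\cap B_{\rho/2}(x)=\emptyset$.
\end{itemize}
\end{lemma}

\begin{proof}
Assume $x=0$ and $\rho=1$, and let $A:=D_t$ in case (i), $A:=E_t$ in case (ii). By the Hardy--Littlewood maximal inequality, there is $x_0\in B_{1/8}\setminus A$ such that $|A\cap B_1\cap B_R(x_0)|\le C\delta_0R^d$ for all $R>0$. We claim that, for small $\delta_0$,
\begin{equation}\label{claimdens}
\hh(y,A')\ge2\qquad\text{if }A'\subseteq A\setminus B_R(x_0),\quad |y-x_0|=R\le\tfrac34 .
\end{equation}
Let $\sigma:=\delta_0^{1/(2d)}$. For $r\ge\sigma R$ we have $|A\cap B_1\cap B_r(y)|\le C\delta_0^{1/2}r^d$. We use \eqref{extball} in $B_{\sigma R}(y)$, this bound in the rest of $B_1$, and $|y|\le7/8$ outside $B_1$. This gives
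$$
\hh(y,A')\ge(c-C\delta_0^{1/2})(\sigma R)^{-s}-CR^{-s}-C,
$$
and \eqref{claimdens} follows.

In case (i), let $R:=\dist(x_0,D_t)>0$. Since $D_{t'}\subseteq D_t$ for $t'\le t$, property (V) with $\xi=-|\cdot-x_0|$ gives $\hh(y,D_t)\le0$ at a nearest point $y$. Hence $R>3/4$.

In case (ii), let $0<R_0<\min\{\dist(x_0,E_t),3/4\}$ and $R(t'):=R_0+t'-t$. If the closed ball $\overline B_{R(t')}(x_0)$ touched $E_{t'}\subseteq A$ for the first time while $R(t')\le3/4$, then (V) would give $\hh\le1$ at a contact point, against \eqref{claimdens}. Thus $E_{t+1}\cap B_{3/4}(x_0)=\emptyset$.
\end{proof}

\begin{lemma}\label{energy}
Let $B\subset\subset\Omega$ be a ball. Then $\I(B\cap D_t,B\setminus D_t)\le\Per(B)$ for all $t>0$. If $u\in C^1(\Omega)$, then also $\int_B|\D u|^{-1}\ud x\le\Per(B)$.
\end{lemma}

\begin{proof}
For small $\e>0$ set
$$
w(x):=\min_{z\in\R^d}\Big\{u(z)+\frac1\e\,(|x-z|-\e)_+^2\Big\}.
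$$
The function $w$ is semiconcave, $u-C_1\e\le w\le u$, and every minimizer $z$ satisfies $|x-z|\le C_1\e$, for some $C_1$ depending on $h_0$. Let $x$ be a point of twice differentiability of $w$ with $u(x)>C_1\e/h_0$, and let $z\in\Omega$ be a corresponding minimizer. Then
\begin{equation}\label{transl}
w(z'+x-z)-w(x)\le u(z')-u(z)\qquad\text{for all }z'\in\R^d ,
\end{equation}
so $u$ is touched from below at $z$ by a $C^2$ function $\ffi$ with $\D\ffi(z)=\D w(x)$. This gradient does not vanish: otherwise $u\ge u(z)-CR^2$ in $B_R(z)$, and \eqref{balls} would yield $u(z)\ge u(z)-CR^2+cR^{1+s}$ for all small $R$. Property (V) for $D_t$ with $\xi=\ffi-t$, together with \eqref{transl} and \eqref{incl}, gives
$$
-\hh\big(x,\{w\le w(x)\}\big)\ge-\hh(z,D_{u(z)})\ge|\D w(x)|^{-1}.
$$
Since $\D w\ne0$ almost everywhere in the region under consideration, the level sets of $w$ which meet $B$ are negligible for small $\e$. Therefore the functions
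$$
I_r(x):=\int_{\R^d\setminus B_r(x)}\operatorname{sgn}\big(w(x)-w(y)\big)K(y-x)\ud y
$$
satisfy $\lim_{r\to0}I_r\ge|\D w|^{-1}$ almost everywhere in $B$. Moreover, $\D w(x)\ne0$ implies $|x-z|>\e$, and $\{w\le w(x)\}$ contains the ball $B_{|x-z|}(z)$. Hence $I_r\ge-C\e^{-s}$ by \eqref{extball}.

Now integrate $I_r$ over $A:=B\cap\{w\le t\}$. The contribution of $A\times A$ vanishes by antisymmetry, the sign is $-1$ on $A\times(B\setminus A)$, and the remaining part is at most $\Per(B)$. By Fatou's Lemma,
$$
\int_A|\D w|^{-1}\ud x+\I(A,B\setminus A)\le\Per(B).
$$
We have $B\cap D_t\subseteq A$, and each point of $B\setminus D_t$ lies outside $A$ for small $\e$. Letting $\e\to0$ we get the first claim. For the second one, take $t>\max u$ and notice that $\D w(x)=\D u(z)$, with $z\to x$ as $\e\to0$.
\end{proof}

\begin{corollary}\label{volume}
For every $t_*>0$ there exists $C>0$ such that
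$$
|\{t<u\le t+\tau\}|\le C\tau^{\frac s{1+s}}\qquad\text{for all }t\ge t_*,\ \tau>0 .
$$
In particular $|E_t\cap D_t|=0$ for all $t>0$.
\end{corollary}

\begin{proof}
We may assume that $\tau$ is small. Let $t<u(x)\le t+\tau$ and $R:=(2C_0\tau)^{1/(1+s)}$. By \eqref{balls}, there is $y\in D_t\cap B_R(x)$, and $|D_t\cap B_R(y)|>\delta_0R^d$ by Lemma \ref{density}. Hence $\int_{D_t\cap B_{2R}(x)}K(z-x)\ud z\ge cR^{-s}$. Cover $\{u\ge t_*\}$ by finitely many balls whose doubles are compactly contained in $\Omega$, integrate in $x$, and apply Lemma \ref{energy} to the double balls.
\end{proof}

\section{Regularity of flat evolutions}\label{secflat}

We write points of $\R^d$ as $x=(x',x_d)$, and we fix $\beta:=3s/4$.

\subsection{Improvement of flatness}

\begin{definition}
Let $x_0\in\Omega$ and $\rho^{1+s}<u(x_0)$. The flow is \emph{$(\lambda,\rho)$-trapped} at $x_0$, in the direction of the unit vector $e$, if for $|t-u(x_0)|\le\rho^{1+s}$ we have
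$$
E_t\cap B_\rho(x_0)\subseteq\{(x-x_0)\cdot e\le\lambda\rho\},\qquad D_t\cap B_\rho(x_0)\subseteq\{(x-x_0)\cdot e\ge-\lambda\rho\}.
$$
\end{definition}

\begin{lemma}\label{improve}
There exists a universal $k_0$ with the following property. If $k\ge k_0$ and the flow is $(2^{-j\beta},2^{-j}\rho)$-trapped at $x_0$ in some direction $e^j$ for $j=0,\dots,k$, then the same holds for $j=k+1$.
\end{lemma}

\begin{proof}
Assume that the claim fails for a sequence of flows with $k\to+\infty$. We normalize so that $x_0=0$, the boundary passes through $x_0$ at time $0$, $2^{-k}\rho=1$, and $e^k$ is the vertical direction. Set $a:=2^{-k\beta}$. Since $E_t\cup D_t=\R^d$, we have $|e^j-e^{j+1}|\le C2^{-j\beta}$. Therefore, for $1\le R\le2^k$ and $|t|\le R^{1+s}$,
\begin{equation}\label{growth}
E_t\cap B_R\subseteq\{x_d\le CaR^{1+\beta}\},\qquad D_t\cap B_R\subseteq\{x_d\ge-CaR^{1+\beta}\}.
\end{equation}
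On any bounded set of points $(x',t)$, and for large $k$, we can define
$$
w_k^+:=\tfrac1a\max\{x_d\in[-1,1]:(x',x_d)\in E_t\},\qquad w_k^-:=\tfrac1a\min\{x_d\in[-1,1]:(x',x_d)\in D_t\},
$$
$$
h_k:=\frac1a\int_{-1}^1\big(\chi_{E_t}(x',x_d)-\chi_{\{x_d<0\}}\big)\ud x_d .
$$
Then $w_k^-\le h_k\le w_k^+$, and $h_k$ is nonincreasing in $t$. Along a subsequence, $h_k\to h$ weakly$^*$ in $L^\infty_{\rm loc}(\R^{d-1}\times\R)$. Let $w^+$ be the upper half-relaxed limit of $w_k^+$, and $w^-$ the lower one of $w_k^-$. We have $w^-\le h\le w^+$ almost everywhere, and the three functions are bounded in absolute value by $C(1+|x'|+|t|^{1/(1+s)})^{1+\beta}$.

\emph{Step 1: the limit inequalities.} For $r>0$ and $z$ ranging in $\R^{d-1}$, set
$$
\LL_r\ffi(x'):=2\,\mathrm{p.v.}\!\int_{|z|<r}\frac{\ffi(x'+z)-\ffi(x')}{|z|^{d+s}}\ud z,\quad c_r:=\int_{|z|>r}\frac{2\ud z}{|z|^{d+s}},\quad J_r(x',t):=\int_{|z|>r}\frac{2h(x'+z,t)}{|z|^{d+s}}\ud z .
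$$
Notice that $\LL:=\LL_\infty$ is a positive multiple of $-(-\Delta)^{(1+s)/2}$. The function $J_r$ is continuous in $x'$, locally uniformly in $t$, and nonincreasing in $t$. We choose its representative which is left continuous in $t$, and hence upper semicontinuous. We claim that, in the viscosity sense,
\begin{equation}\label{limitsub}
\partial_tw^+-\LL_rw^++c_rw^+\le J_r .
\end{equation}

Let $\ffi$ be smooth and let $w^+-\ffi$ attain at $(x',t)$ a strict maximum in a cylinder of radius larger than $r$. Along a subsequence, $w_k^+-\ffi$ has maximum points $(x_k',t_k)\to(x',t)$, with $w_k^+(x_k',t_k)\to w^+(x',t)$. Let $x_k:=(x_k',aw_k^+(x_k',t_k))\in E_{t_k}$. By (V) with $\xi=x_d-a\ffi$,
$$
\partial_t\ffi(x',t)\le-\frac1a\hh(x_k,E_{t_k})+o(1)=\frac2a\,\mathrm{p.v.}\!\int(\chi_{E_{t_k}}-\chi_{\Pi_k})(y)K(y-x_k)\ud y+o(1),
$$
where $\Pi_k:=\{y_d\le(x_k)_d\}$. Fix a large $R$ and split the last integral in three parts.

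Outside the cylinder $\{|y'-x_k'|<R,\ |y_d|<R\}$ we use \eqref{growth} on dyadic annuli. The contribution is at most $CR^{\beta-s}+C2^{-ks}/a=CR^{\beta-s}+o(1)$. Inside this cylinder, the integrand vanishes for $|y_d|\ge C_Ra$. In the part where $|y'-x_k'|<r$, the set $E_{t_k}$ lies below the graph of $a\ffi$ plus a constant, touching it at $x_k$, so the contribution is at most $\LL_r\ffi(x',t)+o(1)$. The remaining part contributes
$$
2\int_{r<|z|<R}\frac{h_k(x_k'+z,t_k)-w^+(x',t)}{|z|^{d+s}}\ud z+o(1).
$$
For $\tau>0$ and large $k$, the function $h_k(\cdot,t_k)$ is bounded from above by its average over the times in $(t-2\tau,t-\tau)$. Letting $k\to+\infty$, $R\to+\infty$ and $\tau\to0$, we obtain \eqref{limitsub}. In the same way, using $D_t$, we find that $w^-$ satisfies the opposite inequality, with the right continuous representative of $J_r$.

\emph{Step 2: the limit is affine.} The inequality \eqref{limitsub} is linear, so by the standard sup-convolution argument it also holds in the sense of distributions. For a nonnegative test function $\zeta$ this gives
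$$
0\le c_r\iint(w^+-h)\zeta\le\iint w^+(\partial_t\zeta+\LL_r\zeta)+\iint h\,(\LL-\LL_r)\zeta .
$$
The right-hand side is bounded as $r\to0$, since $\beta<s$, while $c_r\to+\infty$. Hence $w^+=h$ almost everywhere, and $\partial_th\le\LL h$. Likewise $w^-=h$ almost everywhere, and $\partial_th\ge\LL h$.

Thus $h$ is an entire solution of the fractional heat equation of order $1+s$, with parabolic growth of order $1+\beta<1+s$. By the Liouville theorem for this equation \cite{fr}, $h$ is affine in $x'$ and independent of $t$. (Indeed, representing $h$ through its values at a time $T$ earlier, one gets $|\D^2h|\le CT^{(\beta-1)/(1+s)}$ for all large $T$.)

\emph{Step 3: conclusion.} Now $J_r=c_rh$. Letting $r\to0$ in \eqref{limitsub}, we see that $w^+\le h$ at each point where $w^+$ is touched from above by a smooth function. Maximizing $w^+-h$ minus a steep paraboloid centered at any given point, we deduce that $w^+\le h$ everywhere. Similarly $w^-\ge h$, and therefore $w_k^\pm\to h$ locally uniformly.

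Since the origin belongs to both sets at time $0$, we have $h=b\cdot x'$ for some $b\in\R^{d-1}$. Then the flow is $(o(a),1/2)$-trapped at $0$ in the direction of $(-ab,1)$, which is a contradiction for large $k$.
\end{proof}

\subsection{From flatness in measure to classical solutions}
We shall use the following special case of the Schauder theory in \cite{mp}.

\begin{theorem}\label{schauder}
Let $\kappa\in(0,1)$ with $s+\kappa\ne1$, and $\lambda>0$. Let $m(x',t,z)$ be measurable, with $\lambda\le m$ and $\|m(\cdot,t,z)\|_{C^\kappa}\le1/\lambda$ for all $t,z$. If $G(\cdot,t)$ is bounded in $C^\kappa(\R^{d-1})$, then the problem
$$
\partial_tw=\int_{\R^{d-1}}\big(w(x'+z,t)-w(x',t)-\D w(x',t)\cdot z\big)\frac{m(x',t,z)}{|z|^{d+s}}\ud z+G,\qquad w(\cdot,0)=0,
$$
has a solution for $0\le t\le1$, in the time integrated sense, such that $\sup_t\|w(\cdot,t)\|_{C^{1+s+\kappa}}\le C\sup_t\|G(\cdot,t)\|_{C^\kappa}$, with $C=C(d,s,\kappa,\lambda)$.
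\end{theorem}

\begin{definition}\label{defreg}
A set $A$ is \emph{$\delta$-flat} in a ball $B$ if $|(A\triangle\Pi)\cap B|\le\delta|B|$ for some half-space $\Pi$, whose boundary need not meet $B$.

A point $x\in\Omega$ is \emph{regular} if, in suitable coordinates and near $(x,u(x))$, we have $E_t=\{x_d\le f(x',t)\}$, where $f,\D f,\D^2f,\partial_tf$ are continuous and
\begin{equation}\label{graph}
\partial_tf=-\sqrt{1+|\D f|^2}\;\hh\big((x',f),E_t\big).
\end{equation}
Otherwise $x$ is \emph{singular}.
\end{definition}

\begin{theorem}\label{epsreg}
There exist universal constants $L\ge4$ and $\delta,\theta,\kappa\in(0,1)$ with the following property. Let $t_0:=u(x_0)\ge t_*>0$ and $0<\rho\le1$, with $\rho^{1+s}\le t_0/2$. Assume that
$$
E_{\bar t}\text{ is $\delta$-flat in }B_{L\rho}(x_0)\quad\text{for some }\bar t\in\big[t_0-\rho^{1+s},\,t_0-\tfrac12\rho^{1+s}\big].
$$
Then all points of $U:=B_{\theta\rho}(x_0)\cap\{|u-t_0|<(\theta\rho)^{1+s}\}$ are regular, and $E_{t_0}$ has interior and exterior tangent balls of radius $\theta\rho$ at $x_0$. Moreover $u\in C^1(U)$, $|\D u|\,\hh=1$ in $U$, and
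\begin{equation}\label{holderU}
|\D u(x)-\D u(y)|\le C\rho^{-d-3}|x-y|^\kappa\qquad\text{for }x,y\in U,
\end{equation}
where $C$ depends on $E_0$, $s$ and $t_*$.
\end{theorem}

\begin{proof}
We translate and rescale so that $x_0=0$, $t_0=0$ and $\rho=1$.

\emph{Step 1: the boundary lies in a thin slab.} Let $\e>0$ be small, let $\Pi$ be the half-space given by the assumption, and suppose $\delta|B_L|\le\delta_0\e^d$. We apply Lemma \ref{density} in balls of radius $\e$. It follows that a point $y\in B_{L-1}$ does not belong to $E_t$ for $t\ge-1/4$ if $\dist(y,\Pi)\ge\e$, and does not belong to $D_{\bar t}$ if $\dist(y,\Pi^c)\ge\e$.

Hence a point $y\in B_1$ with $\dist(y,\Pi^c)\ge2\e$ lies in a ball of radius $L/4$ disjoint from $D_{\bar t}$, at distance $\e$ from its boundary. If $L$ is large in terms of $\e$, then \eqref{balls} shows that $y\notin D_t$ for $t\le1$. The origin belongs to both sets at time $0$, so after a rotation
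$$
E_t\cap B_1\subseteq\{x_d\le4\e\},\qquad D_t\cap B_1\subseteq\{x_d\ge-4\e\}\qquad\text{for }|t|\le\tfrac14 .
$$

\emph{Step 2: the boundary is a $C^{1,\beta}$ graph.} Fix a large universal $k_1\ge k_0$, and let $64\,\e\le2^{-k_1(1+\beta)}$. Consider any $x\in B_{1/8}$ with $|u(x)|\le1/8$. At $x$ the flow is $(2^{-j\beta},2^{-j-3})$-trapped in the vertical direction for $j\le k_1$. By Lemma \ref{improve} it is trapped for all $j$, in directions which converge at the rate $2^{-j\beta}$ and differ from the vertical one by at most $C2^{-k_1\beta}$.

As in \cite{crs}, it follows that in a space-time cylinder of universal size
$$
E_t=\{x_d\le f(x',t)\},\qquad D_t=\{x_d\ge f(x',t)\},
$$
where $f$ and $\D f$ are continuous, $|\D f|\le1$, and $f(\cdot,t)$ is universally bounded in $C^{1,\beta}$. By (V), $f$ is a viscosity solution of \eqref{graph}.

\emph{Step 3: the boundary is of class $C^2$.} Suppose that $f(\cdot,t)$ is bounded in $C^{1,\gamma}$, with $s/2<\gamma<1$, in a cylinder of size $8b$. Let $F(p):=\int_0^p(1+\tau^2)^{-(d+s)/2}\ud\tau$. Integrating in the vertical variable we obtain, at $x=(x',f(x',t))$,
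\begin{equation}\label{Hgraph}
\hh(x,E_t)=-2\,\mathrm{p.v.}\!\int_{|z|<b}F\Big(\frac{f(x'+z,t)-f(x',t)}{|z|}\Big)\frac{\ud z}{|z|^{d-1+s}}+g(x',t).
\end{equation}
Here $g$ is the contribution of the complement of $x+\{|y'|<b,\ |y_d|<2b\}$. It is bounded and Lipschitz in $x'$, and it is continuous in $t$ by Corollary \ref{volume}.

Write the argument of $F$ as $p+q$, with $p:=\D f(x',t)\cdot z/|z|$, and set $\Theta:=F(p+q)-F(p)-F'(p)q$. The term $F(p)$ is odd in $z$ and gives no contribution. With $W:=\sqrt{1+|\D f|^2}$, equation \eqref{graph} becomes
\begin{equation}\label{linear}
\partial_tf=\int_{|z|<b}\big(f(x'+z,t)-f(x',t)-\D f(x',t)\cdot z\big)\frac{m}{|z|^{d+s}}\ud z+G,
\end{equation}
where
$$
m:=2WF'(p),\qquad G:=2W\int_{|z|<b}\frac{\Theta\ud z}{|z|^{d-1+s}}-Wg .
$$
The coefficient $m$ is even in $z$, bounded from below, and of class $C^\gamma$ in $x'$. We have $|q|\le C|z|^\gamma$. When $x'$ is replaced by $y'$, the quantity $q$ changes by at most $C\min\{|z|,|x'-y'|\}^\gamma$, and $p$ by at most $C|x'-y'|^\gamma$. Since $\Theta=q^2\int_0^1(1-\tau)F''(p+\tau q)\ud\tau$, it follows that
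$$
|\Theta|\le C|z|^{2\gamma},\qquad|\Theta(x',t,z)-\Theta(y',t,z)|\le C|z|^{2\gamma-\kappa'}|x'-y'|^{\kappa'}\quad\text{for }0<\kappa'\le\gamma .
$$
Hence $G(\cdot,t)$ is bounded in $C^{\kappa'}$ for every $\kappa'<\min\{\gamma,2\gamma-s\}$.

We regard \eqref{linear} as a linear equation, with given continuous coefficients $m$ and $G$. Let $\zeta$ be a smooth cutoff function supported in $\{|x'|<b,\ |t|<b\}$, and extend $m$ by cutting off $\D f$ outside $\{|x'|\le2b\}$. Then $\zeta f$ is a viscosity solution of a problem of the form considered in Theorem \ref{schauder}. The new source terms come from the derivatives of $\zeta$, from the region $|z|>b$, and from the commutator
$$
\int_{|z|<b}\big(f(x'+z,t)-f(x',t)\big)\big(\zeta(x'+z,t)-\zeta(x',t)\big)\frac{m}{|z|^{d+s}}\ud z ;
$$
all of them are bounded in $C^{\kappa'}$. The mollifications of the solution given by Theorem \ref{schauder} solve the same equation up to uniformly small errors. By comparison, this solution coincides with $\zeta f$.

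We conclude that, in a smaller cylinder, $f(\cdot,t)$ is bounded in $C^{1+\gamma'}$ for every $\gamma'<\min\{\gamma+s,2\gamma\}$. Starting from $\gamma=\beta>s/2$, after finitely many steps we reach $\gamma'>1$. Then $\D^2f$ is continuous and universally bounded, and \eqref{graph} holds classically. This proves the claims on regular points and on tangent balls.

\emph{Step 4: the arrival time.} The function $f$ is bounded in $C^2$ in space and is Lipschitz in time. By interpolation, $\D f$ and the integral in \eqref{Hgraph} are H\"older continuous in $(x',t)$, with universal exponent and constant. By Corollary \ref{volume}, $g$ is H\"older continuous in $t$, with exponent $s/(1+s)$ and constant $C\rho^{-d}$.

We now go back to the original variables, where $\partial_tf\le-h_0$ by Proposition \ref{arrival}. Since $u(x',f(x',t))=t$, the implicit function theorem shows that $u$ is $C^1$, with $\D u=-\nu/\hh$, where $\nu$ is the outer normal. In particular $\hh\ge h_0$. As $u$ is Lipschitz, the previous H\"older bounds yield \eqref{holderU}.
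\end{proof}

\section{Growth of the speed near nonflat points}\label{secspeed}

In this section we show that the speed is large wherever Theorem \ref{epsreg} fails to apply at many scales.

\subsection{Two geometric lemmas}
The first lemma replaces \eqref{jacobi}. It is essential that its error terms do not depend on the sets.

\begin{lemma}\label{conformal}
There exist universal constants $\e_0,C>0$ with the following property. Let $e$ be a unit vector, $0<\e\le\e_0$, and $y=x+\e e$. Let $\eta\in C^2(\R^d)$ satisfy
$$
0<\eta\le2,\qquad\eta(x)=1,\qquad|\D\eta|+|\D^2\eta|\le\sigma\le1,
$$
and set $\mu:=|e+\e\D\eta(x)|$. Let $A,A'$ be closed sets such that $\overline B_{\e\eta(z)}(z)\subseteq A'$ for every $z\in A$, and such that $\hh(x,A)$ and $\hh(y,A')$ are finite. Then there exists $\Gamma\ge0$ such that
\begin{equation}\label{conf1}
\mu^{-s}\,\hh(x,A)\ge\hh(y,A')+2\Gamma-C\sigma\e .
\end{equation}
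Moreover, for all $R\ge1$, all unit vectors $e'$, and all $\zeta\in C^2_c(B_R(x))$ with $\zeta\ge0$ and $\|\zeta\|_{C^2}\le1$,
\begin{equation}\label{conf2}
C_R\,\Gamma\ge\e\int_A(e'-e)\cdot\D\zeta\ud z-C_R\,\e(\sigma+\e),
\end{equation}
where $C_R$ depends only on $d$, $s$ and $R$.
\end{lemma}

\begin{proof}
Let $p:=\D\eta(x)$. Choose a rotation $O$ such that $\mu\,O^Te=e+\e p$ and $|O-\mathrm{Id}|\le C\sigma\e$, and define the linear map
$$
Mz:=\frac{\mu Oz-z}{\e}-(p\cdot z)e .
$$
Then $|M|\le C\sigma$ and $e\cdot Mz=0$ for all $z$. Let $\chi\in C^\infty_c(B_1)$ be equal to $1$ near the origin, and set
$$
N(z):=\frac{e+\chi(z-x)M(z-x)}{|e+\chi(z-x)M(z-x)|},\qquad\Phi(z):=z+\e\,\eta(z)N(z).
$$
We have $N(x)=e$ and $\D N(x)=M$, so that
$$
\Phi(x)=y,\qquad\D\Phi(x)=\mu O,\qquad|\D\Phi-\mathrm{Id}|+|\D^2\Phi|\le C\sigma\e .
$$
In particular $\Phi$ is a diffeomorphism of $\R^d$ if $\e_0$ is small. Since $|N|=1$, we have $\Phi(A)\subseteq A'$. By \eqref{incl},
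$$
\hh(y,\Phi(A))=\hh(y,A')+2\Gamma,\qquad\text{where }\Gamma:=\int_{A'\setminus\Phi(A)}K(z-y)\ud z .
$$

We compute the left-hand side by the change of variables $\Phi$. As $\D\Phi(x)$ is conformal,
$$
\big|\det\D\Phi(z)\,K(\Phi(z)-y)-\mu^{-s}K(z-x)\big|\le C\sigma\e\min\{|z-x|,1\}K(z-x),
$$
and the right-hand side is integrable, because $0<s<1$. Furthermore, the sets $\Phi^{-1}(B_r(y))$ and $B_{r/\mu}(x)$ differ by a shell of volume $O(r^{d+1})$, whose contribution to the principal value is $O(r^{1-s})$. Therefore $|\hh(y,\Phi(A))-\mu^{-s}\hh(x,A)|\le C\sigma\e$, which gives \eqref{conf1}.

The map $\Phi'(z):=z+\e\eta(z)e'$ is also a diffeomorphism sending $A$ into $A'$. Hence
$$
(R+1)^{d+s}\,\Gamma\ge\int_{A'}\zeta-\int_{\Phi(A)}\zeta\ge\int_{\Phi'(A)}\zeta-\int_{\Phi(A)}\zeta .
$$
On $B_{R+1}(x)$ we have $|\Phi(z)-z-\e e|+|\det\D\Phi(z)-1|\le C_R\sigma\e$. Changing variables,
$$
\Big|\int_{\Phi(A)}\zeta-\int_A\zeta-\e\int_Ae\cdot\D\zeta\Big|\le C_R\,\e(\sigma+\e).
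$$
The same holds for $\Phi'$ and $e'$, and \eqref{conf2} follows.
\end{proof}

\begin{lemma}\label{nonflat}
For every $\delta>0$ there exists $c_1=c_1(d,s,\delta)>0$ with the following property. Assume that $A$ is not $\delta$-flat in $B_1$ and that $\I(A\cap B_1,B_1\setminus A)\le\Per(B_1)$. Then for every unit vector $e$ there exist a unit vector $e'$ and $\zeta\in C^2_c(B_1)$, with $\zeta\ge0$ and $\|\zeta\|_{C^2}\le1$, such that
$$
\int_A(e'-e)\cdot\D\zeta\ud z\ge c_1 .
$$
\end{lemma}

\begin{proof}
Otherwise, let $A_k$ and $e^k$ be counterexamples for $c_1=1/k$. The functions $\chi_{A_k}$ are bounded in $W^{s,1}(B_1)$. Along a subsequence, $\chi_{A_k}\to\chi_A$ in $L^1(B_1)$ and $e^k\to e$. In the limit, $(e'-e)\cdot\D\chi_A\ge0$ in $B_1$ in the sense of distributions, for every unit vector $e'$.

Every vector $z$ with $z\cdot e<0$ is a positive multiple of some $e'-e$. Hence $\chi_A$ is a nonincreasing function of $x\cdot e$ in $B_1$, and $A$ agrees in $B_1$ with a half-space. Then $A_k$ is $\delta$-flat for large $k$, a contradiction.
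\end{proof}

\subsection{The lower bound on the speed}
From now on $L$ and $\delta$ are the constants of Theorem \ref{epsreg}.

\begin{theorem}\label{speed}
There exist universal constants $\alpha_0\in(0,s]$ and $C>0$ with the following property. Let $0<r\le r_0$, and assume that $h_0r_0^s\le1$, $t_1\ge4r_0^{1+s}$ and $B_{Lr_0}(x_0)\subset\subset\Omega$. Suppose that
\begin{equation}\label{hyp}
E_{t_1-\rho^{1+s}}\text{ is not $\delta$-flat in }B_{L\rho}(x_0),\qquad\text{for every }\rho\in[r,r_0].
\end{equation}
Then
$$
|\D u(x)|\le\frac C{h_0}\Big(\frac r{r_0}\Big)^{\alpha_0}
$$
at every differentiability point $x\in B_r(x_0)$ of $u$ such that $t_1-r^{1+s}\le u(x)\le t_1$.
\end{theorem}

\begin{proof}
Assume $x_0=0$. We shall fix first a large $\Lambda\ge2$, and then a small $\alpha_0$. Until $\Lambda$ is fixed, the constants $c,C$ are independent of it.

\emph{Step 1: the barrier.} Let $R^{1+s}:=2\Lambda r^{1+s}$. For $t\le t_1$ set
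$$
X:=(R^2+|x|^2)^{\frac{1+s}2},\qquad S:=\Lambda(t_1-t),\qquad\ell:=\big(X^2+(X-S)^2\big)^{\frac1{2+2s}},\qquad\phi:=h_0\Big(\frac{r_0}{\ell}\Big)^{\alpha_0}.
$$
Notice that $X\le\ell^{1+s}$, $S\le\sqrt2\,\ell^{1+s}$ and $\ell^{1+s}\le C(X+S)$. We have
$$
\D(\ell^{2+2s})=(4X-2S)\D X,\qquad\D^2(\ell^{2+2s})=(4X-2S)\D^2X+4\D X\otimes\D X .
$$
Since $X$ is convex, the term $-2S\,\D^2X$ is nonpositive, and we get
\begin{equation}\label{spaceder}
|\D\log\ell|\le C\ell^{-1},\qquad\D^2\log\ell\le C\ell^{-2}\,\mathrm{Id}.
\end{equation}
Moreover $\partial_t\log\phi=-\frac{\alpha_0\Lambda}{1+s}(X-S)\ell^{-2-2s}$, whence
\begin{equation}\label{timeder}
\ell^{1+s}\partial_t\log\phi\le\alpha_0\Lambda\quad\text{everywhere},\qquad\ell^{1+s}\partial_t\log\phi\le-\frac{\alpha_0\Lambda}6\quad\text{where }S\le\frac X2 .
\end{equation}

For $\omega>0$, consider the function
$$
\Psi(x,t,y,t'):=t-t'-\frac{|x-y|}{\phi(x,t)}-\frac{(t-t')^2}{\omega},\qquad x\in E_t,\quad y\in D_{t'},\quad\frac{t_1}2\le t'\le t\le t_1 .
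$$
We claim that $\Psi\le0$ if $\omega$ is small enough. This implies the theorem. Indeed, let $x$ be as in the statement, take $t=u(x)$ and $t'=u(y)$, and let $y\to x$ in the direction of $-\D u(x)$. We get $|\D u(x)|\le1/\phi(x,u(x))$, and at such points $\ell\le C\Lambda r$.

\emph{Step 2: the viscosity inequalities.} Assume by contradiction that $\Psi$ has a positive maximum, attained at $(x,t,y,t')$. Set $\tau:=t-t'$ and $\e:=|x-y|$. From now on $\phi$, $\ell$, $X$, $S$, when written without arguments, are evaluated at $(x,t)$.

Since $\Psi>0$, we have $0<\tau<\omega$ and $\e<\tau\phi$. In particular $\e/\ell\to0$ as $\omega\to0$. Since $u(x)-u(y)\ge\tau$, we also have $\e\ge h_0\tau>0$. Therefore $\phi>h_0$, that is,
\begin{equation}\label{located}
\ell<r_0,\qquad\text{and so}\qquad t_1-t\le r_0^{1+s},\qquad\ell^s\phi\le h_0r_0^s\le1 .
\end{equation}
For small $\omega$ it follows that $t'>t_1/2$. Set
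$$
e:=\frac{y-x}\e,\qquad p:=\D\log\phi(x,t),\qquad\mu:=|e+\e p|,\qquad V:=\phi\,\Big(1-\frac{2\tau}\omega\Big),
$$
and notice that $|V|\le\phi$. We apply (V) to $E_t$, freezing $(y,t')$, and to $D_{t'}$, freezing $(x,t)$. As $|E_{t'}\cap D_{t'}|=0$, we obtain
\begin{equation}\label{twoineq}
\mu\,\hh(x,E_t)\le V+\e\,\partial_t\log\phi,\qquad\hh(y,E_{t'})=-\hh(y,D_{t'})\ge V,
\end{equation}
and both curvatures are finite. Finally, maximality in the space variables gives $|z-z'|\ge\e\,\phi(z,t)/\phi$ for all $z\in E_t$ and $z'\in D_{t'}$. Hence
\begin{equation}\label{ballsin}
\overline B_{\e\phi(z,t)/\phi}(z)\subseteq E_{t'}\qquad\text{for every }z\in E_t .
\end{equation}

\emph{Step 3: comparison of the two curvatures.} We rescale space and time parabolically so that $\ell=\ell(x,t)$ becomes $1$, keeping the same notation. Then $|V|\le1$ by \eqref{located}, $|p|\le C\alpha_0$, and $\e$ is as small as we wish. By \eqref{spaceder},
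$$
\log\frac{\phi(z,t)}{\phi}\ge p\cdot(z-x)-C\alpha_0|z-x|^2\quad\text{for }|z-x|\le c,
$$
while $\log(\phi(z,t)/\phi)\ge-\alpha_0\log(1+C|z-x|)$ for all $z$. Thus, for a large universal $C_1$,
$$
\eta(z):=\exp\Big(\frac{p\cdot(z-x)}{1+|z-x|^2}-C_1\alpha_0\log\big(1+|z-x|^2\big)\Big)\le\frac{\phi(z,t)}{\phi}\qquad\text{for all }z .
$$
For small $\alpha_0$, the function $\eta$ satisfies the assumptions of Lemma \ref{conformal} with $\sigma=C\alpha_0$, and $\D\eta(x)=p$. In view of \eqref{ballsin}, we can apply the lemma with $A=E_t$ and $A'=E_{t'}$. Combining \eqref{conf1} and \eqref{twoineq} we find
$$
\mu^{1+s}\big(V+2\Gamma-C\alpha_0\e\big)\le V+\e\,\partial_t\log\phi .
$$
Since $|\mu^{1+s}-1|\le C\alpha_0\e$ and $|V|\le1$, there is a universal $C_2\ge1$ such that
\begin{equation}\label{key}
0\le\Gamma\le\e\,\big(\partial_t\log\phi+C_2\alpha_0\big).
\end{equation}

\emph{Step 4: the contradiction.} We fix $\Lambda:=12C_2$. If $S\le X/2$, the right-hand side of \eqref{key} is negative by \eqref{timeder}, which is impossible. Hence $S>X/2$, and \eqref{key} and \eqref{timeder} give
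\begin{equation}\label{upper}
\Gamma\le C\alpha_0\e .
\end{equation}

In the original variables, let $\rho^{1+s}:=t_1-t=S/\Lambda$. From $S>X/2\ge R^{1+s}/2$ and \eqref{located} we get $\rho\in[r,r_0]$. Moreover $c\ell\le\rho\le\ell$ and $|x|\le\ell$. By \eqref{hyp} and Lemma \ref{energy}, the set $E_t$ satisfies the assumptions of Lemma \ref{nonflat} in $B_{L\rho}$, up to a dilation.

In the variables of Step 3, this ball has radius between two universal constants, and it is contained in $B_{L+1}(x)$. Lemma \ref{nonflat} and \eqref{conf2} therefore yield
$$
\Gamma\ge\e\,\big(c-C\alpha_0-C\e\big),
$$
with universal $c,C>0$. This contradicts \eqref{upper} if $\alpha_0$ is a small universal constant and $\omega$ is small enough.
\end{proof}

\section{Regularity of the arrival time}\label{secmain}

We can now state and prove the main result of the paper.

\begin{theorem}\label{main}
For every $d\ge2$ and $s\in(0,1)$ there exists $\alpha=\alpha(d,s)\in(0,s]$ with the following property. Let $\Omega\subset\R^d$ be a bounded open set with $C^2$ boundary and with $\hh(\cdot,\overline\Omega)>0$ on $\partial\Omega$. Let $E_t$ be the level set flow of $\overline\Omega$, and let $u$ be its arrival time. Then:
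\begin{itemize}
\item[(i)] $u\in C^{1,\alpha}_{\rm loc}(\Omega)$.
\item[(ii)] A point $x\in\Omega$ is regular if and only if $\D u(x)\ne0$. In this case $|\D u(x)|\,\hh(x,E_{u(x)})=1$.
\item[(iii)] For every $t_*>0$ there exists $c>0$ such that, at every regular point $x$ with $t:=u(x)\ge t_*$, the set $E_t$ has interior and exterior tangent balls of radius
$$
c\,\hh(x,E_t)^{-1/\alpha}.
$$
In particular, the principal curvatures of $\partial E_t$ at $x$ are bounded by $c^{-1}\hh(x,E_t)^{1/\alpha}$.
\item[(iv)] The set of singular points is relatively closed in $\Omega$ and has Hausdorff dimension at most $d-\alpha$.
\end{itemize}
\end{theorem}

\begin{proof}
Fix $t_*>0$. Below, $c$ and $C$ may depend on $\Omega$, $s$ and $t_*$. Choose $r_0\in(0,1]$ such that $h_0r_0^s\le1$, $4r_0^{1+s}\le t_*$ and $Lr_0<h_0t_*/2$. Then $B_{Lr_0}(x)\subset\subset\Omega$ whenever $u(x)\ge t_*$.

Let $u(x)\ge t_*$ and $0<r\le r_0$, and set $t_1:=u(x)+r^{1+s}/2$. For $\rho\in[r,r_0]$, the time $t_1-\rho^{1+s}$ lies between $u(x)-\rho^{1+s}$ and $u(x)-\rho^{1+s}/2$. So, according to whether \eqref{hyp} fails or holds with $x_0=x$, we can apply Theorem \ref{epsreg} or Theorem \ref{speed}. Since $u$ is Lipschitz, at least one of the following is true:
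\begin{itemize}
\item[(a)] the conclusions of Theorem \ref{epsreg} hold at $x$ for some $\rho\ge r$, and $B_{cr^{1+s}}(x)\subseteq U$;
\item[(b)] $|\D u|\le Cr^{\alpha_0}$ at all differentiability points of $u$ in $B_{cr^{1+s}}(x)$.
\end{itemize}

Let $x,y$ be differentiability points with $u(x)\ge t_*$ and $|x-y|$ small, and choose $r:=|x-y|^{\kappa/(2d+6)}$. Then $y\in B_{cr^{1+s}}(x)$. In case (a), \eqref{holderU} gives $|\D u(x)-\D u(y)|\le C|x-y|^{\kappa/2}$. In case (b), the same difference is at most $Cr^{\alpha_0}$. In both cases
$$
|\D u(x)-\D u(y)|\le C|x-y|^\alpha,\qquad\text{with }\alpha:=\frac{\alpha_0\kappa}{2d+6}.
$$
As $u$ is Lipschitz and $t_*$ is arbitrary, this proves (i).

Assume now that $u(x)\ge t_*$ and $\D u(x)\ne0$, and choose $r:=c\,|\D u(x)|^{1/\alpha_0}$. If $c$ is small, then $r\le r_0$ and (b) fails. Hence (a) holds: the point $x$ is regular, $|\D u(x)|\,\hh=1$, and there are tangent balls of radius $\theta r$. Since $\alpha\le\alpha_0$ and $\D u$ is bounded, this gives (iii). Conversely, at a regular point we can differentiate in time the identity $u(x',f(x',t))=t$, and find $\D u\ne0$. This completes the proof of (ii).

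Finally, let $\mathcal S$ be the set of singular points with $u\ge t_*$, which is compact by (i) and (ii). On its $r$-neighbourhood $\mathcal S_r$ we have $|\D u|\le Cr^\alpha$, for small $r$. By Lemma \ref{energy}, $|\D u|^{-1}$ is locally integrable in $\Omega$. Hence $|\mathcal S_r|\le Cr^\alpha$, and (iv) follows.
\end{proof}

In the next statement we set $\hh:=+\infty$ at singular points, in agreement with Theorem \ref{main}(ii).

\begin{corollary}\label{blowup}
Under the assumptions of Theorem \ref{main}, let $x_0\in\Omega$ be a singular point and $T:=u(x_0)$. Then there exist $c,C>0$ such that, for every $t<T$ close to $T$, we can find $x\in\{u=t\}$ with
$$
|x-x_0|\le C(T-t)^{\frac1{1+s}}\qquad\text{and}\qquad\hh(x,E_t)\ge c\,(T-t)^{-\frac\alpha{1+s}}.
$$
In particular, if the flow is classical on $(0,T)$ and its fractional curvature stays bounded as $t\to T^-$, then it is classical on a longer time interval.
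\end{corollary}

\begin{proof}
By \eqref{balls}, the set $D_t$ meets the ball of radius $C(T-t)^{1/(1+s)}$ centered at $x_0$. By continuity this ball contains a point $x$ with $u(x)=t$. By Theorem \ref{main}, $|\D u(x)|\le C|x-x_0|^\alpha$, which is the first claim.

If the curvature stays bounded, it follows that the compact set $\{u=T\}$ contains no singular point. Then $\D u\ne0$ in a neighbourhood of this set, and so on $\{T\le u\le T+\tau\}$ for small $\tau>0$. We conclude by Theorem \ref{main}(ii).
\end{proof}

\begin{remark}
If $\Omega=B_R$, then $u(x)=c\,(R^{1+s}-|x|^{1+s})$ for a universal $c>0$. Therefore (i) and (iii) cannot hold with $\alpha>s$. In particular, in contrast with the classical flow, the arrival time is in general not of class $C^{1,1}$.
\end{remark}

\end{document}
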